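# Large deviations principle for the largest eigenvalue of polynomials in non-Gaussian Wigner matrices

Claude

*Autonomous unpublished manuscript*

## Abstract

We show that the largest eigenvalue of any self-adjoint noncommutative polynomial, with matrix coefficients, in independent real Wigner matrices obeys a large deviations principle. The only hypothesis on the normalized entries is that $-t^{-\alpha}\log\mathbb P(\pm\xi>t)$ converge in $(0,+\infty]$ for some $\alpha\in(0,2]$, so every bounded law is covered. The speed is $N^{\alpha/2}$, and the rate function is an infimum over finite rank perturbations of a free semicircular system. For Rademacher entries it is the Gaussian rate function in degree one, but can differ from it in degree two.

## 1 Introduction and main result

The large deviations of the largest eigenvalue of one Wigner matrix are now well understood. Ben Arous, Dembo and Guionnet [7] treated the GOE. For stretched exponential entries, Augeri [3], building on Bordenave and Caputo [8], showed that deviations come from a few large entries, which act as a finite rank perturbation of a typical matrix. Guionnet and Husson [14] proved that sharp sub-Gaussian laws, such as the Rademacher law, give the GOE rate function. After [5], Cook, Ducatez and Guionnet [11] obtained a full principle for sub-Gaussian laws under some regularity conditions, among them a bound on the second derivative of the log-Laplace transform.

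For several matrices, the law of large numbers is the strong convergence theorem of Haagerup and Thorbjørnsen [17], extended to Wigner matrices by Anderson [1]. The corresponding large deviations are recent. Austin [6] obtained them for polynomials in Haar unitary matrices. Guionnet, Husson and Reker obtained them for Gaussian matrices, first in degree one with matrix coefficients [15], then for polynomials of any degree [16]. For stretched exponential entries, normalized traces of polynomials were studied in [4].

The results of [6, 15, 16] rely on invariance or on exact Gaussian integration. The spherical integral computations of [14, 5, 11] use that the matrix depends linearly on independent entries. To our knowledge, the problem for general polynomials was open for every non-Gaussian law. We solve it here for real symmetric matrices.

### 1.1 Main result

Let $\mu$ be a law on $\mathbb R$ with mean $0$ and variance $1$, and let $\xi$ have law $\mu$. Let $X=(X_1,\dots,X_d)$ be the symmetric $N\times N$ matrices with entries
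$$X_i(j,l)=\xi_{ijl}/\sqrt N\quad(j<l),\qquad X_i(j,j)=\sqrt2\,\xi_{ijj}/\sqrt N,$$
where the $\xi_{ijl}$ are independent with law $\mu$.

**1.1 Assumption.** For some $\alpha\in(0,2]$, the limits $\kappa_\pm=\lim_{t\to\infty}-t^{-\alpha}\log\mathbb P(\pm\xi>t)$ exist in $(0,+\infty]$.

Bounded laws satisfy this with $\alpha=2$ and $\kappa_\pm=\infty$. We set $\kappa(t)=\kappa_\pm|t|^\alpha$ for $\pm t>0$, and $\kappa(0)=0$. We write $\Lambda(t)=\log\mathbb Ee^{t\xi}$, and $\Lambda^*$ for its Legendre transform.

Fix a self-adjoint $P\in M_r(\mathbb C)\otimes\mathbb C\langle x_1,\dots,x_d\rangle$. For a $d$-tuple $Z$ of bounded symmetric operators, let $\lambda(Z)$ be the top of the spectrum of $P(Z)$. Let $\lambda_*$ be its value on a free semicircular system. We write $|\cdot|$ for Euclidean and Hilbert–Schmidt norms, and $\|Z\|=\max_i\|Z_i\|$ for the operator norm. The function $\lambda$ is Lipschitz on $\|\cdot\|$-bounded sets.

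The rate function is an infimum over the following objects. A *Jacobi tuple* $T$ consists of $d$ symmetric block tridiagonal operators on $\bigoplus_{\ell\ge0}\mathbb R^{n_\ell}$, where $n_0\ge0$, $n_1\ge1$ and $n_{\ell+1}\ge dn_\ell$. The operator $T_i$ has diagonal blocks $A_i^\ell$ and subdiagonal blocks $B_i^\ell$. We put
$$B^\ell=[B_1^\ell\cdots B_d^\ell],\qquad \Gamma^\ell=(B^\ell)^TB^\ell,$$
and require $A^\ell=0$ and $\Gamma^\ell=\mathrm{Id}$ for all large $\ell$.

If this holds for every $\ell$, we call $T$ *free*. Its subdiagonal parts are then isometries with orthogonal ranges which raise the level. Thus $T$ is a direct sum of copies of the semicircular system on the full Fock space, and $\lambda(T)=\lambda_*$. Every Jacobi tuple is a finite rank perturbation of a free one.

**The cost when $\alpha<2$.** For a tuple $A$ of symmetric $n\times n$ matrices, let $T(A)$ be the free tuple with $n_\ell=nd^\ell$, with $A^0$ replaced by $A$. Only these tuples are allowed, and their cost is
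$$I(T(A))=I(A)=\sum_i\Big(\sum_{j<l}\kappa(A_i(j,l))+\sum_j\kappa\big(A_i(j,j)/\sqrt2\big)\Big).$$

**The cost when $\alpha=2$.** A *core* $(A,a,\theta)$ consists of a tuple $A$ of symmetric $n\times n$ matrices, a number $\theta>0$, and exponents
$$a_1=\dots=a_b=0,\qquad a_{b+1},\dots,a_n\in\{\tfrac14,\tfrac12,\tfrac34\},$$
for some $0\le b\le n$. We require $A_i(j,j)=0$ for $j>b$. Its cost is
$$I_0(A,a,\theta)=\frac12\sum_{i,j,l}c_{jl}(A_i(j,l)),\qquad c_{jl}(t)=\begin{cases}\kappa(t)&\text{if }a_j+a_l<1,\\ \theta^2\Lambda^*(t/\theta)&\text{if }a_j+a_l=1,\\ t^2/2&\text{if }a_j+a_l>1.\end{cases}$$
Let $\gamma$ be the standard Gaussian law, let $\pi_{b,n}=(\mu^{\otimes b}\otimes\gamma^{\otimes(n-b)})^{\otimes d}$, and set
$$I_{b,n}(\Gamma)=\sup_{Q=Q^T}\Big\{\operatorname{tr}Q\Gamma-\log\int e^{z^TQz}\,d\pi_{b,n}(z)\Big\}.$$
The allowed objects are the Jacobi tuples equipped with a core $(A^0,a,\theta)$. Their cost is $I(T)=I_0(A^0,a,\theta)+I_1(T)$, where
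$$I_1(T)=I_{b,n_0}(\Gamma^0)+\sum_{\ell\ge1}\Big(\frac14\sum_i|A_i^\ell|^2+\frac12\operatorname{tr}(\Gamma^\ell-\mathrm{Id}-\log\Gamma^\ell)\Big).$$

In both cases, we define $F(y)=\inf\{I(T):\lambda(T)>y\}$.

**1.2 Theorem.** *Under Assumption 1.1, $\lambda(X)$ satisfies a large deviations principle (LDP) with speed $N^{\alpha/2}$ and good rate function*
$$J(x)=\begin{cases}\sup_{y<x}F(y)&\text{if }x\ge\lambda_*,\\ +\infty&\text{if }x<\lambda_*.\end{cases}$$
*The function $J$ vanishes only at $\lambda_*$.*

Taking $P=\pm Q^*Q$ gives an LDP for the norm and for the least singular value of any polynomial $Q(X)$. Even for $P=x_1$, the theorem removes the condition on $\Lambda''$ in [11].

Let $J_\gamma$ denote the rate function when $\mu=\gamma$. The next result shows that the universality found in [14] extends to matrix coefficients, but not to higher degree.

**1.3 Proposition.** *Let Assumption 1.1 hold with $\alpha=2$.*

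*(a) $J\le J_\gamma$.*

*(b) If $\Lambda(t)\le t^2/2$ for all $t$ and $P$ has degree one, then $J=J_\gamma$.*

*(c) If $\mu$ has an atom and $P=-x_1^2-x_2^2$, then $J<J_\gamma$ on some interval $(-\varepsilon,0]$.*

The Rademacher law satisfies the hypotheses on $\mu$ in both (b) and (c).

## 2 Heuristics

When $\alpha<2$, forcing a corner of $X$ to be close to $A$ has probability about $e^{-N^{\alpha/2}I(A)}$. The other entries stay typical, and $X$ looks like $T(A)$ when seen from that corner. This is the mechanism of [3].

When $\alpha=2$, three more mechanisms have a cost of order $N$.

First, a coordinate may be replaced by a flat unit vector on $m_j\approx\theta N^{a_j}$ sites. A matrix element $t$ between two such vectors costs $m_jm_l\Lambda^*(t\sqrt{N/m_jm_l})\approx Nc_{jl}(t)$.

Second, the images of these vectors under the $X_i$ may have an atypical Gram matrix. Their coordinates have law $\mu$ for a single site and are nearly Gaussian for a spread vector, which gives $I_{b,n}$.

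Third, the rest of the matrices may act atypically on these images, then on the next images, and so on. All these vectors are delocalized, so this part of the cost is Gaussian.

## 3 Outline of proof

Theorem 1.2 will follow from two estimates, valid for all $y<x$:
$$\limsup_N N^{-\alpha/2}\log\mathbb P(\lambda(X)\ge x)\le-F(y),\tag{1}$$
$$\liminf_N N^{-\alpha/2}\log\mathbb P(\lambda(X)>y)\ge-F(y).\tag{2}$$

The plan is that of [3]: isolate a sparse exceptional part, reduce it up to permutation to a finite-dimensional object, and replace the rest by a model whose outliers can be computed.

For $\alpha=2$ the exceptional part cannot be read from the size of the entries. In Section 5 we locate it using an approximate orbit of a random vector under words in $X$. Removing $o(N)$ coordinates makes this orbit flat. We then show that, on flat orbits, the remaining block can be replaced by a Gaussian one at the exponential scale. Section 6 deduces (1), (2) and the theorem. Section 7 proves Proposition 1.3.

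Several ingredients have precedents. Testing with a random vector underlies [14] and [6]. Fixing its localized part, and separating scales around $N^{-1/4}$ by pigeonholing, come from [11]. Lemma 5.3 is a several-matrix form of Trotter's tridiagonalization [20], used for large deviations in [13]; its unitary analogue is in [6]. We also use Lindeberg's method, as in [10], and Marton's coupling [18]. The results we quote are stated in the Appendix.

## 4 Concentration inequalities and exponential tightness

Let $\alpha=2$, so that $\mu$ is sub-Gaussian. A net argument gives, for each $L$, a constant $R_L\geq 1$ such that for $N$ large
$$\mathbb P(\|X\|>R_L)\le e^{-LN}.\tag{3}$$
Since $\mathbb Ee^{c\xi^2}<\infty$ for some $c>0$, Jensen's inequality gives, for $p$ independent copies of $\xi$ and any event $E$,
$$\mathbb E\big[\xi_1^2+\dots+\xi_p^2\,\big|\,E\big]\le C\big(p-\log\mathbb P(E)\big).\tag{4}$$
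We also have
$$\Lambda^*(t)\ge ct^2,\qquad \Lambda^*(t)\sim t^2/2\ \ (t\to0),\qquad \liminf_{t\to\pm\infty}\Lambda^*(t)/t^2\ge\kappa_\pm.\tag{5}$$
For the last bound, use $u\xi\le\kappa'\xi_+^2+u^2/(4\kappa')$ with $u>0$ and $0<\kappa'<\kappa_+$, and argue symmetrically for $\kappa_-$.

**4.1 Proposition.** *For $\alpha\in(0,2]$ and $\delta>0$, we have $N^{-\alpha/2}\log\mathbb P(\lambda(X)\le\lambda_*-2\delta)\to-\infty$.*

*Proof.* Let $\mathcal N$ count the eigenvalues of $P(X)$ above $\lambda_*-\delta$. By 8.1, $\mathbb P(\mathcal N\ge cN)\to1$ for some $c>0$. Changing one row and column of the $X_i$ changes $P(X)$ by a matrix of bounded rank. Hence 8.3 gives $\mathbb P(\mathcal N=0)\le e^{-c'N}$, which settles the case $\alpha<2$.

Let $\alpha=2$. Call $X$ *regular* if $\|X\|\le R_L$ and every sum of at most $N^{7/4}$ of the $\xi_{ijl}^2$ is at most $N^{15/8}$. By (3), Chernoff's inequality and a union bound, regularity fails with probability at most $2e^{-LN}$.

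Apply 8.3 to the Hamming distance from the set of regular tuples with $\mathcal N\ge cN$. Outside an event of probability $e^{-c'N^{3/2}}$, $X$ differs from such a tuple $X'$ in at most $N^{7/4}$ variables. If $X$ is regular too, then $|P(X)-P(X')|^2=O(N^{7/8})$. The Hoffman–Wielandt inequality forces $\lambda(X)>\lambda_*-2\delta$. Finally let $L\to\infty$. ∎

For $\alpha<2$, the next lemma replaces the convex concentration inequalities of [3], since $\lambda$ is no longer convex. Let $t_N=(\log N)^{2/\alpha}$, and obtain $X^{\le}$ from $X$ by deleting the entries with $|\xi_{ijl}|>t_N$.

**4.2 Lemma.** *Let $\alpha<2$ and $-\log\mathbb P(E_N)=O(N^{\alpha/2})$. One can couple $X$, conditioned on $E_N$, with an unconditioned copy $X'$ so that $\|X^{\le}-X'\|\to0$ in probability.*

*Proof.* The conditioned law of $X^{\le}$ has relative entropy $O(N^{\alpha/2})$ with respect to its unconditioned product law. Generate the entries $e$ one at a time, coupling maximally the law of each entry given the previous ones with its unconditioned law. Let $p_e$ be the conditional probability of disagreement. Pinsker's inequality and the chain rule give $\mathbb E\sum_ep_e^2=O(N^{\alpha/2})$.

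Decompose $X_i^{\le}-X_i'^{\le}$ into a predictable part and a martingale. The predictable part has squared Hilbert–Schmidt norm at most $Ct_N^2N^{-1}\sum p_e^2$. The martingale has increments bounded by $Ct_N/\sqrt N$. Its predictable quadratic variation is diagonal, with $j$-th entry at most
$$Ct_N^2N^{-1}\sum_{e\text{ in row }j}p_e\le Ct_N^2\Big(N^{-1}\sum_ep_e^2\Big)^{1/2}.$$
These three quantities are at most $N^{-c}$ with probability tending to one, so 8.4 applies. Lastly, $\mathbb P(X'^{\le}=X')\to1$. ∎

## 5 Exponential equivalences

Throughout this section $\alpha=2$.

### 5.1 First step: approximate orbits

Identify $\mathbb C^r\otimes\mathbb C^M$ with the real $M\times2r$ matrices. A family $V=(v_w)$ of such vectors, indexed by the words of length at most $m$ in $d$ letters, is a real $M\times k$ matrix, with $k=k(m,d,r)$. Put $U=(v_w)_{|w|<m}$ and $Y_i=(v_{iw})_{|w|<m}$. For a tuple $Z$ of size $M$ and $\varepsilon>0$, define
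$$\rho(Z,V)=\Big(\sum_i|Z_iU-Y_i|^2\Big)^{1/2},\qquad \mathcal V(Z)=\{V:|v_\emptyset|\le1,\ \rho(Z,V)\le\varepsilon\}.$$
We call $(Z_iU-Y_i)_i$ the *residual*. The function $\rho(Z,\cdot)$ is $\sqrt d(\|Z\|+1)$-Lipschitz.

The map sending $V$ to $v_\emptyset$ and the residual is triangular, with determinant $\pm1$. Hence **the volume $\Omega_M$ of $\mathcal V(Z)$ does not depend on $Z$**. It is the volume of the unit ball in dimension $2rM$ times that of the $\varepsilon$-ball in dimension $(k-2r)M$.

**5.1 Lemma.** *Let $y<x$ and $R,\eta>0$. There are $m\geq1$, $\varepsilon>0$, a real polynomial $q$ with $q\le0$ on $(-\infty,y]$, and a linear function $\Phi(V)$ of $V^TV$, such that the following holds for large $M$ and $\|Z\|\le R$.*

*(i) If $\lambda(Z)\ge x$ and $V$ is uniform on $\mathcal V(Z)$, then $\mathbb P(\Phi(V)\ge3)\ge e^{-\eta M}$.*

*(ii) If $|v_\emptyset|\le2$, $\rho(Z,V)\le2\varepsilon$ and $\Phi(V)\ge2$, then $\langle v_\emptyset,q(P(Z))v_\emptyset\rangle>0$.*

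*Proof.* The real scalar product of a uniform point of the unit ball with a given unit vector exceeds $\beta$ with probability at least $\frac12(1-\beta)^{2rM}$. Choose $\beta>0$ so that this is at least $e^{-\eta M}$ for large $M$.

Let $t_0>|x|+|y|$ bound $\|P(Z)\|$, and take
$$q(t)=(t-y)\Big(\frac{t+t_0}{(x+y)/2+t_0}\Big)^{2p}.$$
For $p$ large, $q\ge-1$ on $[-t_0,t_0]$ and $q\ge5/\beta^2$ on $[x,\infty)$. In the situation of (i), we therefore have $\langle v_\emptyset,q(P(Z))v_\emptyset\rangle\ge4$ with probability at least $e^{-\eta M}$.

Write $q(P)=\sum_{|w|\le m}Q_w\otimes w$ and set $\Phi(V)=\operatorname{Re}\sum_w\langle v_\emptyset,(Q_w\otimes\mathrm{Id})v_w\rangle$. By induction on $|w|$, we have $|v_w-w(Z)v_\emptyset|\le C\rho(Z,V)$. So for $\varepsilon$ small, $\Phi(V)$ is within $1$ of $\langle v_\emptyset,q(P(Z))v_\emptyset\rangle$ whenever $|v_\emptyset|\le2$ and $\rho(Z,V)\le2\varepsilon$. Both claims follow. ∎

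Fix these objects, and fix $R'$ such that $|V|\le R'-1$ on $\mathcal V(Z)$ when $\|Z\|\le R$. Let $S=\{1,\dots,s\}$ with $s=o(N)$, let $D=\{s+1,\dots,N\}$, and put $N'=N-s$. A matrix is *$(K,\delta)$-flat* if it lies within Hilbert–Schmidt distance $\delta$ of a matrix whose rows have norm at most $K/\sqrt N$.

Let $Z$ be a random tuple on $\mathbb R^n\oplus\mathbb R^D$, and split $V=(V_0,V_D)$ accordingly. Let $\mathcal F(V_0)$ be the set of $(K,\delta)$-flat $V_D$ such that
$$|v_{\emptyset,D}|\le1,\qquad|v_\emptyset|\le2,\qquad|V|\le R',\qquad\Phi(V)\ge2.$$
This set depends on $V_0$ only through $V_0^TV_0$. Define
$$\Sigma(Z,V_0,t)=\frac1{\Omega_{N'}}\int_{\mathcal F(V_0)}\mathbb P\big(\rho(Z,V)\le t\big)\,dV_D.$$

Given $Z$, $V_0$ and $v_\emptyset$, the constraint $\rho\le t$ confines the other components of $V_D$ to a set no larger in volume than the $t$-ball in dimension $(k-2r)N'$. Lemma 5.1(ii) thus gives, for $\varepsilon\le t\le2\varepsilon$,
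$$\Sigma(Z,V_0,t)\le(t/\varepsilon)^{kN}\Big[\sup_u\mathbb P\big(\langle u,q(P(Z))u\rangle>0\big)+\mathbb P(\|Z\|>R)\Big].\tag{6}$$
The supremum is at most $\mathbb P(\lambda(Z)>y)$. Stirling's formula gives, for any $p=o(N)$,
$$\operatorname{vol}\mathcal F(V_0)\le e^{CN}\Omega_{N'},\qquad \frac{\operatorname{vol}(\text{unit ball of }\mathbb R^{p\times k})}{\Omega_{p+N'}}\le\frac{e^{o(N)}}{\Omega_{N'}},\tag{7}$$
where $C$ depends only on $k,\varepsilon,R'$.

### 5.2 Second step: a Gaussian bulk

Fix $b\le n$ and a tuple $A$ of size $n$ with $\|A\|\le R$. Let $W=W_N:\mathbb R^n\to\mathbb R^S$ be isometries such that
$$We_j=e_j\ \ (j\le b),\qquad\|We_j\|_\infty\to0\ \ (j>b).\tag{8}$$
We consider two tuples of the form
$$Z_i=\begin{pmatrix}A_i&B_i^T\\B_i&H_i\end{pmatrix},\qquad B=[B_1\cdots B_d]\text{ independent of }H.$$

* In $\widehat X$, we take $B_i=X_{i,DS}W$ and $H_i=X_{i,DD}$.
* In $\widehat G$, the rows of $\sqrt NB$ are independent with law $\pi_{b,n}$, and the $H_i$ are independent GOE matrices with the same variances as $X_{i,DD}$.

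By (8) and the central limit theorem, the law of a row of $\sqrt NB$ in $\widehat X$ tends to $\pi_{b,n}$. In both models these rows have identity covariance and a sub-Gaussian constant depending only on $\mu$. Enlarging $R_L$, independently of $n$, we may assume that (3) also holds for $\widehat X-A\oplus0$ and $\widehat G-A\oplus0$.

**5.2 Proposition.** *Let $(Z,Z')$ be $(\widehat X,\widehat G)$ or $(\widehat G,\widehat X)$. For each $L$ there is $C$, independent of $n$, $K$ and $\delta\in(0,1)$, such that for $N$ large, uniformly in $V_0$ and $t$,*
$$\Sigma(Z,V_0,t)\le e^{\delta N}\Sigma(Z',V_0,t+C\delta)+e^{-LN}.$$

*Proof.* By (7), it suffices to prove for each $L$, uniformly over $V_D\in\mathcal F(V_0)$, that
$$\mathbb P(\rho(Z,V)\le t)\le e^{\delta N}\mathbb P(\rho(Z',V)\le t+C\delta)+e^{-LN}.\tag{9}$$
Call an event negligible if it has probability $O(e^{-(L+2)N})$. The norms of $Z$ and $Z'$ are at most $R+R_{L+2}$ off a negligible event. At the price of the term $C\delta$, we may therefore assume that all rows of $V_D$ have norm at most $K/\sqrt N$. Let $\tau>0$ be small. In the rest of the proof, implied constants may depend on $K$.

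*Exchanging the bulk.* Let $h(u)=\sqrt{1+u^2}$. Let $\zeta$ be an array of independent variables with density proportional to $e^{-h}$, and set
$$\Xi=(\sqrt NH_iU_D)_i+\sigma\zeta.$$
Define $\Xi'$ from $H'$ in the same way. Choose $\sigma>0$ so small that $\{\sigma\|\zeta\|_1>\tau^2N/2\}$ is negligible, where $\|\cdot\|_1$ is the entrywise norm.

The density of $\Xi$ at $z$ is a constant times $\mathbb Ee^{g}$, where $-g$ is the sum of $h$ over the entries of $(z-\sqrt NHU_D)/\sigma$. One variable $\xi$ of $H$ occurs in at most $2k$ terms, with coefficients $O(N^{-1/2})$. The first three derivatives of $h$ are bounded. So, as a function of $\xi$, we have $|g^{(p)}|=O_\sigma(N^{-p/2})$ for $p=1,2,3$. Taylor's formula gives
$$\mathbb E_\xi e^{g(\xi)}=e^{g(0)}\Big(1+\tfrac12\big(g''(0)+g'(0)^2\big)+O_\sigma(N^{-3/2})\Big)$$
for both laws of $\xi$, uniformly in $z$ and in the other variables. Exchanging the $O(N^2)$ variables one at a time shows that the densities of $\Xi$ and $\Xi'$ agree up to a factor $e^{O_\sigma(\sqrt N)}$, uniformly in $z$.

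Consider the following property of $(B,\Xi)$: some array $z$ with $\|z-\Xi\|_1\le\tau^2N/2$ gives a residual of norm at most $t$ when $z/\sqrt N$ is substituted for $HU_D$. Off a negligible event, $\rho(Z,V)\le t$ implies this property. Its probability changes by a factor $e^{o(N)}$ when $\Xi$ is replaced by $\Xi'$. If $(B,\Xi')$ has the property, then off a negligible event $\|z-\sqrt NH'U_D\|_1\le\tau^2N$. These two arrays then differ by more than $\tau$ in at most $\tau N$ rows.

*Exchanging the border.* Couple the rows of $B$ and $B'$ independently, so that each pair differs by more than $\tau/\sqrt N$ with probability $o(1)$. The event that more than $\tau N$ pairs do so is negligible.

Let $\mathcal J\subset D$ collect both kinds of exceptional rows, so that $\#\mathcal J\le2\tau N$. By flatness, $|V_{\mathcal J}|\le K\sqrt{2\tau}$. On the rows in $D\setminus\mathcal J$, the two exchanges change the residual by $O(\tau)$. On the first $n$ rows the change is
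$$|(B_i-B_i')^TU_D|\le\tau|U_D|+(\|B_i\|+\|B_i'\|)|U_{\mathcal J}|=O(\sqrt\tau).$$

There are at most $e^{\delta N/2}$ choices of $\mathcal J$ if $\tau$ is small. Hence, for some deterministic $\mathcal J$, the following event has probability at least $e^{-2\delta N/3}\mathbb P(\rho(Z,V)\le t)$, up to a negligible term: $\|Z'\|\le R+R_{L+2}$, and the residual of $Z'$ off the rows $\mathcal J$ has norm at most $t+O(\sqrt\tau)$.

*Repairing the exceptional rows.* Resample the rows and columns $\mathcal J$ of $Z'$. The resulting tuple $Z''$ has the law of $Z'$. The fresh entries in any row are centered and uncorrelated, so
$$\mathbb E\big[|Z''_{i,\mathcal J^c\mathcal J}U_{\mathcal J}|^2\,\big|\,Z'\big]\le2|U_{\mathcal J}|^2,\qquad \mathbb E\big[|(Z_i''U)_{\mathcal J}|^2\,\big|\,Z'\big]\le4\tau|U|^2.$$
On the above event, $|Z'_{i,\mathcal J^c\mathcal J}U_{\mathcal J}|$ and $|Y_{i,\mathcal J}|$ are also $O(\sqrt\tau)$. So, with conditional probability at least $1/2$, we have $\rho(Z'',V)\le t+O(\sqrt\tau)$. Taking $\tau$ small in terms of $K$ and $\delta$ proves (9). ∎

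### 5.3 The model with a Gaussian bulk

By changing orthonormal bases in levels $1,2,\dots$ successively, a Jacobi tuple can be put in the *normal form* $B^\ell=\binom{\sqrt{\Gamma^\ell}}{0}$. This changes neither $\lambda(T)$ nor $I(T)$.

**5.3 Lemma.** *(i) We have*
$$\limsup_N\frac1N\log\sup_u\mathbb P\big(\langle u,q(P(\widehat G))u\rangle>0\big)\le-\inf\{I_1(T):A^0=A,\ \lambda(T)\ge y\}.$$

*(ii) Suppose that $A^0=A$, $\lambda(T)>x$, $I_1(T)<\infty$, and $\Gamma^0$ is invertible. There is $K_0$ such that, for large $N$, with probability at least $e^{-N(I_1(T)+\eta)}$, we have $\lambda(\widehat G)>x$ and the rows of $B(B^TB)^{-1/2}$ have norm at most $K_0/\sqrt N$.*

*Proof.* Fix dimensions $n_0=n$, $n_{\ell+1}\ge dn_\ell$. Write $B=O\sqrt{B^TB}$ with $O$ an isometry. Complete the columns of $O$ to an orthonormal basis of $\mathbb R^D$, independently of $H$, and let the first $n_1$ vectors span level $1$. In this basis the $H_i$ are still independent GOE matrices, independent of $B$. Repeat the operation with the block joining level $1$ to its complement, and continue up to a fixed depth.

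This puts the first levels of $\widehat G$ in normal form, with independent parameters $\Gamma^0,A^1,\Gamma^1,\dots$. Each $A_i^\ell$, $\ell\geq1$, has density proportional to $e^{-N|A_i^\ell|^2/4}$. Each $\Gamma^\ell$ is $N^{-1}\sum z_jz_j^T$, a sum over $N-o(N)$ independent vectors. These have law $\pi_{b,n}$ if $\ell=0$, and are standard Gaussian otherwise. By 8.2, the parameters satisfy an LDP whose rate is the corresponding part of $I_1$.

(i) Take $n_1=dn+2r$, and choose level $1$ to contain the columns of $u_D$. The law of the parameters does not depend on $u$. The number $\langle u,q(P(\widehat G))u\rangle$ involves only the levels up to $m+1$. Continue these levels freely to a Jacobi tuple $T$. If the number is positive, then $\lambda(T)\ge y$. This is a closed condition on the parameters, so the LDP upper bound applies.

(ii) Use the dimensions of $T$. Some finitely supported unit vector satisfies $\langle u,P(T)u\rangle>x$. Hence $\lambda(\widehat G)>x$ once finitely many parameters are close enough to those of $T$.

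It remains to impose the bound on the rows. Let $\mathcal O$ be a small open ball around $\Gamma^0$. By Cramér's theorem, for some $N_0$,
$$\mathbb P\Big(N_0^{-1}\sum_{j\le N_0}z_jz_j^T\in\mathcal O\Big)>e^{-N_0(I_{b,n}(\Gamma^0)+\eta/2)}.$$
This persists when we add the condition $\max_j|z_j|\le K_1$, for $K_1$ large. Impose this event on consecutive groups of $N_0$ rows, and bound the leftover rows by $K_1$. By convexity, $B^TB$ is within $o(1)$ of $\mathcal O$. In particular its inverse is bounded, which proves (ii). ∎

### 5.4 The exceptional corner

For a tuple $A$ of size $s$, put
$$\mathcal C_N(A)=\frac1N\sum_i\Big(\sum_{j<l}\Lambda^*\big(\sqrt NA_i(j,l)\big)+\sum_j\Lambda^*\big(\sqrt{N/2}\,A_i(j,j)\big)\Big).$$

**5.4 Lemma.** *Let $s\to\infty$, $s=o(N)$ and $\delta>0$. Let $A^N$ be tuples of size $s$ with $\mathcal C_N(A^N)$ bounded, and let $V^N\in\mathbb R^{s\times k}$ have bounded norm. Along a subsequence, and after permuting $S$, the following holds.*

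*(i) There are $b\le n$, isometries $W$ satisfying (8), and fixed $A$, $V_0$, such that $\|A\|\le\sup_N\|A^N\|$, $\|A^N-WAW^T\|\le\delta$ and $|V^N-WV_0|\le\delta$.*

*(ii) For each large $N$ there is a core $(\widetilde A,a,\theta)$ of size $s$, with the same $b$, such that $\|\widetilde A-A^N\|\le3\delta$ and $I_0(\widetilde A,a,\theta)\le\mathcal C_N(A^N)+\delta$.*

*Proof.* By (5), $\sum_i|A_i^N|^2\le M_0$ for a constant $M_0$.

(i) The $A_i^N$ have a bounded number of eigenvalues of modulus above $\delta/8$. Let $\Theta_N$ be the matrix whose columns are the corresponding unit eigenvectors and the columns of $V^N$. Order its rows by decreasing norm, so that row $j$ has norm $O(j^{-1/2})$. Along a subsequence, the number of columns is fixed and row $j$ converges to some $f_j$, with $\sum|f_j|^2<\infty$.

Choose $b_N\to\infty$ so slowly that the first $b_N$ rows are at total distance $o(1)$ from their limits. Let $\Theta_N'$ retain only the later rows. We may assume that its Gram matrix converges. Apply $\Theta_N'$ to the eigenvectors of the limit with nonzero eigenvalue, and orthonormalize. The resulting vectors tend to $0$ in sup norm, and their span is at distance $o(1)$ from each column of $\Theta_N'$.

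Let the columns of $W$ be $e_1,\dots,e_b$ followed by these vectors. For $b$ large, every column of $\Theta_N$ is eventually as close as we wish to the range of $W$. Subsequential limits $A$ of $W^TA^NW$ and $V_0$ of $W^TV^N$ then satisfy (i).

(ii) We obtain $\widetilde A$ by deleting entries. Each bound below holds for the matrix of absolute values, so overlaps between deletions do no harm. Put
$$r_j^2=\sum_{i,l}A_i^N(j,l)^2,\qquad \varrho_j=N^{1/4}r_j.$$
Fix $\tau$ small and then $M_1$ large. Since $\sum r_j^2\le M_0$, there is $M=M_1^{2^p}$, with $0\le p\le M_0/\tau^2$, such that the indices with $M\le\max(\varrho_j,\varrho_j^{-1})<M^2$ satisfy $\sum r_j^2\le\tau^2$. Delete the following.

1. The rows and columns with these indices. Their norm is at most $2\tau$.
2. The entries with $|A_i^N(j,l)|\le\tau r_jr_l$. Their Hilbert–Schmidt norm is at most $\tau M_0$.
3. The entries with $|A_i^N(j,l)|>r_jr_l/\tau$. They satisfy $\sum_l|A_i^N(j,l)|r_l\le\tau r_j$, so their norm is at most $\tau$ by Schur's test.
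4. The diagonal entries with $j>b$. By (i) and (8), they are at most $\delta+o(1)$ in modulus.
5. The entries in the first $b$ rows and columns with modulus at most $\tau M/\sqrt N$. Their squares sum to $O(s/N)=o(1)$.
6. If $\kappa_\pm=\infty$, the entries with $\pm\sqrt NA_i^N(j,l)\ge\tau M$. By (5) and the bound on $\mathcal C_N$, their Hilbert–Schmidt norm is at most $\tau$ for $M_1$ large.

For $\tau$ small this gives $\|\widetilde A-A^N\|\le3\delta$. Set $\theta=N^{-1/2}$. For $j>b$, set $a_j=\frac14$ if $\varrho_j\ge M$, $a_j=\frac34$ if $\varrho_j\le1/M$, and $a_j=\frac12$ otherwise.

A surviving entry $t$ at $(j,l)$ satisfies $\tau\varrho_j\varrho_l\le\sqrt N|t|\le\varrho_j\varrho_l/\tau$. There are three cases.

* If $a_j+a_l<1$, deletions 1 and 5 give $\sqrt N|t|\ge\tau M$.
* If $a_j+a_l>1$, deletion 1 gives $\sqrt N|t|\le1/(\tau M)$.
* If $a_j+a_l=1$, then $c_{jl}(t)=N^{-1}\Lambda^*(\sqrt Nt)$ exactly.

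By (5), for $M_1$ large, each surviving entry contributes to $I_0$ at most $1+\tau$ times its contribution to $\mathcal C_N$. This proves (ii). ∎

Conversely, let $(A,a,\theta)$ be a core of finite cost. Let $S$ consist of consecutive groups $S_1,\dots,S_n$, of sizes $m_j=1$ for $j\le b$ and $m_j=\lceil\theta N^{a_j}\rceil$ for $j>b$. Put
$$We_j=w_j=\mathbf 1_{S_j}/\sqrt{m_j}.\tag{10}$$
Then $s=o(N)$ and (8) holds.

**5.5 Lemma.** *For every $\delta>0$,*
$$\mathbb P\big(|X_{i,SS}W-WA_i|\le\delta\text{ for all }i\big)\ge e^{-NI_0(A,a,\theta)-o(N)}.$$

*Proof.* The blocks $\Delta=X_{i,S_jS_l}$, $j\le l$, are independent. With $t=A_i(j,l)$, we need both $\Delta w_l-tw_j$ and $\Delta^Tw_j-tw_l$ to be small. Put $p=m_jm_l$ and fix a small $\tau>0$.

If $t=0$, this holds with probability tending to one, since $\mathbb E|\Delta w_l|^2\le2m_j/N$, and similarly for $\Delta^T$. This covers the diagonal blocks with $j>b$.

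If $t\ne0$, $j<l$ and $a_j+a_l<1$, require each of the $p$ variables $\xi$ to lie between $t\sqrt{N/p}$ and $(1+\tau)t\sqrt{N/p}$. Then $|\Delta-tw_jw_l^T|\le\tau|t|$. Since $N/p\to\infty$ and $\kappa(t)<\infty$, the probability is $e^{-N\kappa(t)+o(N)}$. A diagonal entry with $j\le b$ costs $\kappa(t)/2$ in the same way.

If $j<l$ and $a_j+a_l\ge1$, consider the event $E=\{|w_j^T\Delta w_l-t|<\tau\}$. By Cramér's theorem when $p\sim\theta^2N$, and by moderate deviations when $p\gg N$, we have $\mathbb P(E)\ge e^{-Nc_{jl}(t)-o(N)}$.

Given $E$, the $p$ variables are exchangeable. Their second moment matrix is therefore a scalar $\sigma^2$ on the vectors with zero sum. Taking the trace and using (4) gives $(p-1)\sigma^2\le C(p+N)$, so $\sigma^2=O(1)$. Thus
$$\mathbb E\big[|\Delta w_l-w_jw_j^T\Delta w_l|^2\,\big|\,E\big]=(m_j-1)\sigma^2/N\to0.$$
The same holds for $\Delta^T$, and the lemma follows. ∎

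## 6 Large deviations principle for the largest eigenvalue

### 6.1 The upper bound for $\alpha=2$

Suppose that $\mathbb P(\lambda(X)\ge x)\ge e^{-L_0N}$ along a subsequence. To prove (1), it suffices to show that $F(y')\le L_0$ for all $y'<y<x$.

Take $L=L_0+1$, $R=2R_L$ and $\eta\in(0,\frac12)$, and apply Lemma 5.1. Then let $\delta$ be small. Constants $C$ below do not depend on $\delta$, $K$ or $n$. We pass to subsequences freely.

Given $X$, let $V$ be uniform on $\mathcal V(X)$. The event $E=\{\|X\|\le R_L,\ \Phi(V)\ge3\}$ satisfies
$$\mathbb P(E)\ge e^{-N(L_0+\eta)-o(N)}.\tag{11}$$
We shrink $E$ twice while preserving (11).

*Locating the exceptional coordinates.* Denote the rows of $V$ by $V(j)$, and set
$$g_N(K)=\mathbb E\Big[\sum_j|V(j)|^2\,\mathbf 1_{|V(j)|>K/\sqrt N}\,\Big|\,E\Big]\le R'^2.$$
We may assume that $g_N(K)\to g(K)$ for each integer $K$. The sequence $g(K)$ decreases to a limit $g(\infty)$. Choose $K$ with $g(K)-g(\infty)<\delta^2/2$. Choose $K_N\to\infty$ so slowly that $g_N(K_N)\to g(\infty)$ and $s=\lceil R'^2N/K_N^2\rceil\to\infty$.

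At most $s$ rows have norm above $K_N/\sqrt N$. By Markov's inequality, with conditional probability at least $1/2$ the other rows form a $(K,\delta)$-flat matrix. Now $\binom Ns=e^{o(N)}$, and the law of $(X,V)$ is invariant under permutations. We may therefore add to $E$ the condition that $V_D$ is $(K,\delta)$-flat.

*Freezing the corner.* A bounded set in dimension $O(s)$ has a $\delta$-net of size $e^{o(N)}$. So there are deterministic bounded matrices $V^N$ and $\Psi_i^N$ for which we may add to $E$ the conditions $|V_S-V^N|\le\delta$ and
$$X_{SS}\in\mathcal K=\{A':\|A'\|\le R_L,\ |A_i'U^N-\Psi_i^N|\le\delta\text{ for all }i\}.$$
Here $U^N$ is the part of $V^N$ indexed by words of length less than $m$.

The set $\mathcal K$ is compact and convex. Let $A^N$ minimize $\mathcal C_N$ on it. By 8.2,
$$\mathbb P(X_{SS}\in\mathcal K)\le e^{-N\mathcal C_N(A^N)}.$$
Thus $\mathcal C_N(A^N)$ is bounded, by (11). Lemma 5.4 provides $b,n,W,A,V_0$, which define $\widehat X$ and $\widehat G$.

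*Passing to the Gaussian bulk.* On $E$ we have $|V_S-WV_0|\le2\delta$ and $|(X_{i,SS}-A_i^N)U^N|\le2\delta$. Hence $|(W^TX_{i,SS}W-A_i)U_0|\le C\delta$. Applying the contraction $W^T\oplus\mathrm{Id}$ to the residual of $X$ gives
$$\rho\big(\widehat X,(V_0,V_D)\big)\le\varepsilon+C\delta.$$
For $\delta$ small we also have $V_D\in\mathcal F(V_0)$.

The conditional density of $V$ is at most $1/\Omega_N$, and $X_{SS}$ is independent of $\widehat X$. Integrating out $V_S$ with (7) gives
$$\mathbb P(E)\le e^{-N\mathcal C_N(A^N)+o(N)}\,\Sigma(\widehat X,V_0,\varepsilon+C\delta).$$
Apply Proposition 5.2, then (6), then Lemma 5.3(i). Take $\delta$ so small that $C\delta\le\varepsilon$ and $e^\delta(1+C\delta/\varepsilon)^k\le e^\eta$. The terms $e^{-LN}$ are negligible because $L>L_0+2\eta$. Comparison with (11) yields a Jacobi tuple $T$ with
$$A^0=A,\qquad\lambda(T)\ge y,\qquad\limsup_N\mathcal C_N(A^N)+I_1(T)\le L_0+3\eta.$$

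*Building an allowed tuple.* Fix one large $N$. Take the direct sum of $T$ with a free tuple whose level $0$ has dimension $s-n$. This does not decrease $\lambda$. It does not increase $I_1$, since Jensen's inequality in the added Gaussian variables gives $I_{b,s}(\Gamma^0\oplus\mathrm{Id})\le I_{b,n}(\Gamma^0)$.

Rotate level $0$ by an orthogonal matrix extending $W$. This fixes $e_1,\dots,e_b$, so it preserves $\pi_{b,s}$ and $I_1$. The corner is now $WAW^T$. Replace it by the core of Lemma 5.4(ii).

The new tuple has cost at most $L_0+4\eta+\delta$, and its value of $\lambda$ is at least $y-C\delta$. Indeed the corner moves by at most $4\delta$, and all norms are bounded in terms of $R$ and $L_0$, by (12) below. Letting $\delta\to0$ and then $\eta\to0$ gives $F(y')\le L_0$. ∎

### 6.2 The lower bound for $\alpha=2$

Let $T$ have finite cost $I=I_0+I_1$ and core $(A,a,\theta)$, and suppose $\lambda(T)>x>y$. In normal form, moving $\Gamma^0$ slightly towards $\mathrm{Id}$ does not increase the cost, by convexity. So we may assume that $\Gamma^0$ is invertible.

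Take $L=I+1$, $R=\|A\|+R_L$ and $\eta\in(0,\frac1{10})$, and apply Lemma 5.1. Define $W$ by (10), and let $\delta<\eta/2$ be small.

Given $\widehat G$, let $V$ be uniform on $\mathcal V(\widehat G)$. Let $E$ be the intersection of the event in Lemma 5.3(ii) with $\{\|\widehat G\|\le R,\ \Phi(V)\ge3\}$. Then $\mathbb P(E)\ge e^{-N(I_1+2\eta)-o(N)}$.

*Flatness.* On $E$, the projection of $V_D$ on the columns of $B$ has rows of norm $O(N^{-1/2})$. Given $B$ and $E$, the law of $V_D$ is invariant under the orthogonal maps fixing these columns. The coordinates of the remaining part therefore have fourth moments $O(N^{-2})$. Hence
$$\mathbb E\Big[\sum_{j\in D}|V(j)|^2\,\mathbf 1_{|V(j)|>K/\sqrt N}\,\Big|\,E\Big]=O(K^{-2}).$$
For $K$ large, $V_D$ is thus $(K,\delta)$-flat with conditional probability at least $1/2$.

Cover the possible values of the first $n$ rows of $V$ by finitely many $\delta$-balls. By (7), one of their centers $V_0$ satisfies $\Sigma(\widehat G,V_0,\varepsilon+C\delta)\ge e^{-N(I_1+3\eta)}$. Proposition 5.2 then gives, with a larger $C$,
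$$\Sigma(\widehat X,V_0,t)\ge e^{-N(I_1+4\eta)},\qquad t=\varepsilon+C\delta.$$

*Returning to $X$.* Let $\Pi=\mathrm{Id}-WW^T$ on $\mathbb R^S$. The residual of $X$ at $(WV_0,V_D)$ is the isometric image of the residual of $\widehat X$ at $(V_0,V_D)$, plus the following term on the rows $S$:
$$(X_{i,SS}W-WA_i)U_0+\Pi X_{i,SD}U_D.$$

Fix $V_D\in\mathcal F(V_0)$, and let $E'=\{\rho(\widehat X,(V_0,V_D))\le t\}$. By (7), we may ignore those $V_D$ with $\mathbb P(E')<e^{-L'N}$, for a large $L'$ independent of $\delta$. Let $U'$ be within $\delta$ of $U_D$, with rows of norm at most $K/\sqrt N$.

Take a single column of $X_{i,SD}$ and permute its entries within the groups $S_j$. This preserves the law of $X$ and the event $E'$, and it averages the image of that column under $\Pi$ to zero. Cross terms between different columns therefore vanish, and (4) gives
$$\mathbb E\big[|\Pi X_{i,SD}U'|^2\,\big|\,E'\big]\le\frac{K^2}N\,\mathbb E\big[|X_{i,SD}|^2\,\big|\,E'\big]\le\frac{CK^2(s+L')}N\to0.$$
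Moreover $\mathbb P(\|X_{SD}\|>R_{L'+1}\mid E')\to0$. So, given $E'$, we have $|\Pi X_{i,SD}U_D|\le C\delta$ for all $i$ with probability at least $1/2$.

The event of Lemma 5.5 is independent of these events. We conclude that
$$\Sigma(X,WV_0,t+C\delta)\ge e^{-N(I+5\eta)}.$$
For $\delta$ small, (6) gives $\mathbb P(\lambda(X)>y)+e^{-LN}\ge e^{-N(I+6\eta)}$. Letting $\eta\to0$ and optimizing over $T$ proves (2). ∎

### 6.3 The case $\alpha<2$

We identify a finite tuple $A$ with $A\oplus0$.

**6.1 Lemma.** *For fixed $A$ and $\delta>0$, with probability tending to one,*
$$\lambda(T(A))-\delta\le\lambda(X+A)\le\max\big(\lambda_*,\lambda(T(A))\big)+\delta.$$

*Proof.* Let $\iota:\mathbb R^n\to\mathbb R^N$ be the inclusion. For every word $w$, we claim that $\iota^Tw(X)\iota\to\varphi(w)\mathrm{Id}$ in probability, where $\varphi(w)$ is the semicircular moment.

By exchangeability and 8.1, the off-diagonal entries have second moment $O(1/N)$, and the diagonal entries have the right limiting mean. The variance of a diagonal entry is a sum over pairs of closed walks from one vertex. Only pairs covering a tree, with each edge used exactly twice, can contribute in the limit. A closed walk on a tree uses each edge an even number of times, so the two walks are edge-disjoint and their covariance is zero. This proves the claim.

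Let $T(0)$ be the free tuple with $n_\ell=nd^\ell$. The vectors $c\otimes w(T(0))e_j$, with $c\in\mathbb C^r$ and $j\le n$, span a dense subspace. Test $P(X+A)$ on the corresponding combinations of the $c\otimes w(X)e_j$. By the claim, the Rayleigh quotients converge to those of $P(T(A))$, which gives the lower bound.

For the upper bound, expand the monomials to write $P(X+A)-P(X)=\Theta_NM_N\Theta_N^*$. Here $\Theta_N=\mathrm{Id}_r\otimes(w(X)\iota)_{|w|\le\deg P}$, and $M_N$ is a matrix of fixed size, polynomial in the $\iota^Tw(X)\iota$. An eigenvalue $z>\lambda(X)$ of $P(X+A)$ solves
$$\det\big(\mathrm{Id}-M_N\Theta_N^*(z-P(X))^{-1}\Theta_N\big)=0.$$
By 8.1 we may approximate the resolvent by polynomials. The determinant therefore converges in probability, uniformly on compact subsets of $(\lambda_*,\infty)$, to the same determinant built from $T(0)$. The zeros of the latter are eigenvalues of $P(T(A))$. Since $\|X\|\to2$, the upper bound follows. ∎

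*Proof of (2).* Let $I(A)<\infty$ and $\lambda(T(A))>y$. By Assumption 1.1, the $n\times n$ corner of $X$ is within $\delta$ of $A$ with probability at least $e^{-N^{\alpha/2}(I(A)+o(1))}$. The other entries are independent of this event, and an unconditioned corner tends to zero. For $\delta$ small, Lemma 6.1 gives $\lambda(X)>y$ with conditional probability tending to one. ∎

*Proof of (1).* We may assume $x>\lambda_*$, since $F=0$ below $\lambda_*$. Suppose that $\mathbb P(\lambda(X)\ge x)\ge e^{-L_0N^{\alpha/2}}$ along a subsequence, and let $\eta\in(0,\frac12)$.

Define $\kappa'$ and $I'$ like $\kappa$ and $I$, with $\kappa_\pm$ replaced by $(1-\eta)\kappa_\pm$ when it is finite, and by a constant $M\ge1$ otherwise. Then
$$\mathbb E\exp\big(\kappa'(\xi)\mathbf 1_{|\xi|>t_N}\big)\le1+e^{-c\log^2N}.$$
By Chernoff's inequality, $I'(X-X^{\le})\le L_0+\eta$ outside an event of probability $2e^{-(L_0+\eta)N^{\alpha/2}}$.

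When this bound holds, the entries of $X-X^{\le}$ of modulus at most $\tau$ have squares summing to $O(\tau^{2-\alpha})$. The others lie in a principal submatrix of bounded size $n$. Both bounds are uniform in $M$. Choose $\tau$ small, then $M$ so large that none of the larger entries has a sign of infinite cost.

There are at most $N^n$ positions for the submatrix, and its values range over a bounded set. By permutation invariance and a finite covering, there is a fixed $A$ with $I(A)\le(L_0+\eta)/(1-\eta)$ such that
$$E_N=\{\lambda(X)\ge x,\ \|X-X^{\le}-A\|\le\delta\}$$
satisfies $-\log\mathbb P(E_N)=O(N^{\alpha/2})$ along a subsequence.

Lemma 4.2 shows that $\lambda(X'+A)\ge x-C\delta$ with probability tending to one, where $C$ does not depend on $\delta$. For $\delta$ small, Lemma 6.1 forces $\lambda(T(A))>y$. Letting $\eta\to0$ gives $F(y)\le L_0$. ∎

### 6.4 Proof of Theorem 1.2

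We first show that the cost controls the norm. Let $\alpha=2$. For a unit vector $w$ and $|u|\le c$, sub-Gaussianity gives $\log\int e^{u\langle w,z\rangle^2}d\pi_{b,n}\le u+Cu^2$. Taking $Q=uww^T$, we get, uniformly in $b$ and $n$,
$$I_{b,n}(\Gamma)\ge c\min\big(\|\Gamma-\mathrm{Id}\|,\|\Gamma-\mathrm{Id}\|^2\big)\ge c\|\sqrt\Gamma-\mathrm{Id}\|^2.\tag{12}$$
The case $b=0$ covers the terms of $I_1$ involving $\Gamma^\ell$, $\ell\ge1$. Also $c_{jl}(t)\ge ct^2$. Hence a tuple in normal form lies within $CI(T)^{1/\alpha}$ of a free tuple. The same is true for $\alpha<2$, since the $\ell^2$ norm is at most the $\ell^\alpha$ quasi-norm.

It follows that $F(y)>0$ for $y>\lambda_*$, and that $F(y)\to\infty$ as $y\to\infty$. Moreover $F$ is nondecreasing and vanishes below $\lambda_*$. So $J$ is a good rate function which vanishes only at $\lambda_*$. The LDP upper bound follows from (1) and Proposition 4.1. It implies that $\lambda(X)\to\lambda_*$ in probability, which is the lower bound at $\lambda_*$.

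Now let $x>\lambda_*$ with $J(x)<\infty$, and let $\delta>0$. We claim that $F(x-\delta)<F(x)$. This is clear if $F(x)=\infty$. Otherwise, consider tuples with $\lambda(T)>x$ and cost at most $F(x)+1$. If $\alpha=2$, make the following replacement in normal form:
$$A^\ell\mapsto(1-t)A^\ell,\qquad\Gamma^\ell\mapsto(1-t)\Gamma^\ell+t\,\mathrm{Id}.$$
If $\alpha<2$, replace $A$ by $(1-t)^{1/\alpha}A$. By convexity or homogeneity, the cost is multiplied by at most $1-t$. The tuple moves by $O(\sqrt t)$ in norm, uniformly. Thus $F(x-\delta)\le(1-t)F(x)$ for some $t>0$, which proves the claim.

By (1) and (2), $\mathbb P(\lambda(X)\ge x+\delta)$ is therefore exponentially smaller than $\mathbb P(\lambda(X)>x-\delta)$. Hence
$$\liminf_NN^{-\alpha/2}\log\mathbb P(|\lambda(X)-x|<\delta)\ge-F(x-\delta)\ge-J(x).\qquad∎$$

## 7 Comparison with the Gaussian rate function

*Proof of Proposition 1.3.* When $\mu=\gamma$, we have $c_{jl}(t)=t^2/2$ and $I_{b,n}(\Gamma)=\frac12\operatorname{tr}(\Gamma-\mathrm{Id}-\log\Gamma)$. So all levels have the same cost function.

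(a) Shift the levels of a tuple by one, so that level $0$ is empty. Its cost for any $\mu$ is then its Gaussian cost. Thus $J\le J_\gamma$.

(b) The hypothesis gives $c_{jl}(t)\ge t^2/2$. For $Q\ge0$, write $e^{z^TQz}=\mathbb Ee^{\langle g,\sqrt{2Q}z\rangle}$ with $g$ standard Gaussian. This shows that $\int e^{z^TQz}d\pi_{b,n}$ is at most its Gaussian value.

Given $T$, obtain $\Gamma'$ from $\Gamma^0$ by raising the eigenvalues below $1$ to $1$. The choice $Q=\frac12(\mathrm{Id}-\Gamma'^{-1})\ge0$ gives
$$I_{b,n}(\Gamma^0)\ge\tfrac12\operatorname{tr}(\Gamma'-\mathrm{Id}-\log\Gamma').$$

Let $u$ be a unit vector with $\langle u,P(T)u\rangle>y$. As $P$ has degree one, this number depends on $B^0$ through a term $\operatorname{tr}(M^TB^0)$. The maximum of that term under the constraint $(B^0)^TB^0=\Gamma$ is $\operatorname{tr}\sqrt{M\Gamma M^T}$, which is increasing in $\Gamma$. So we can replace $B^0$ by a block with Gram matrix $\Gamma'$ while keeping $\lambda>y$. The Gaussian cost of the new tuple is at most $I(T)$. Hence $J_\gamma\le J$.

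(c) Let $p=\sum_t\mu(\{t\})^2>0$. Take $n_0=b=2$, all $A^\ell=0$, and $\Gamma^\ell=\mathrm{Id}$ for $\ell\ge1$. Let $\Gamma^0$ be the second moment matrix of $\pi_{2,2}$ conditioned on $\{z_{i,1}=z_{i,2},\ i=1,2\}$. Jensen's inequality gives $I(T)\le-2\log p$. Since $T_i(e_1-e_2)=0$ for both $i$, we have $\lambda(T)=0$. Thus $J(0)\le-2\log p$.

For Gaussian matrices and a fixed unit vector $u$, the probability that $|X_1u|$ and $|X_2u|$ are both at most $2\varepsilon$ is at most $(C\varepsilon)^{2N}$. A net of mesh $\varepsilon/R_L$ gives
$$\mathbb P(\lambda(X)>-\varepsilon^2)\le e^{-LN}+(3R_L/\varepsilon)^N(C\varepsilon)^{2N}.$$
Hence $\lambda_*<0$, and by (2), $J_\gamma(x)\to\infty$ as $x\uparrow0$. On the other hand, $J\le-2\log p$ on $[\lambda_*,0]$. ∎

## 8 Appendix

**8.1 Asymptotic freeness** ([2, Theorem 5.4.2], [1]). Suppose that $\mu$ has all moments. For each word $w$, $N^{-1}\operatorname{tr}w(X)$ converges almost surely and in expectation to the moment $\varphi(w)$ of a free semicircular system. The semicircular trace is faithful, so $\lambda_*$ lies in the support of the limiting spectral measure of $P(X)$. Moreover, the norm of any polynomial in $X$ with matrix coefficients converges almost surely to its semicircular value. We use this last fact only for $\alpha<2$.

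**8.2 Classical large deviations** ([12]). Let $Y$ be a random vector whose Laplace transform is finite near $0$, and let $\Lambda_Y^*$ be the Legendre transform of its logarithm.

* Empirical means of independent copies of $Y$ satisfy an LDP with good convex rate function $\Lambda_Y^*$.
* For compact convex $\mathcal K$, $\mathbb P(Y\in\mathcal K)\le\exp(-\inf_{\mathcal K}\Lambda_Y^*)$.
* If $Y$ is real, centered and of variance one, and $p/N\to\infty$, then $(Np)^{-1/2}\sum_{j\le p}Y_j$ satisfies an LDP with speed $N$ and rate $t^2/2$.

**8.3 Bounded differences** ([9, Theorem 6.2]). If a function $f$ of $p$ independent variables changes by at most $c$ when one variable is changed, then $\mathbb P(\pm(f-\mathbb Ef)\ge t)\le e^{-2t^2/(pc^2)}$.

**8.4 Matrix Freedman inequality** ([19]). Let $Y$ be the terminal value of a martingale of symmetric $N\times N$ matrices, started at $0$, with increments of norm at most $c$ and predictable quadratic variation $\langle Y\rangle$. Then
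$$\mathbb P\big(\|Y\|\ge t,\ \|\langle Y\rangle\|\le v\big)\le2N\exp\Big(-\frac{t^2/2}{v+ct/3}\Big).$$
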